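\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\curve}{\mathcal C}
\newcommand{\mcg}{\operatorname{MCG}^{\pm}(S)}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\title{Residually finite torsion quotients of\\ surface groups and mapping class groups}
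\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $S$ be a closed orientable surface of genus at least three. We prove that the mapping class group of $S$ has an infinite, residually finite, torsion quotient in which the stabiliser of every curve has finite image. Infinite quotients with finite curve stabilisers had previously been obtained only under a residual finiteness hypothesis on hyperbolic groups. It follows that the quotient of the curve complex by any sufficiently deep subgroup of finite index has infinite fundamental group. We also construct infinite, characteristic, residually finite $p$-group quotients of $\pi_1(S)$ in which every proper subsurface has finite image. These are quotients of the $n$-power quotient of $\pi_1(S)$ for every large $n$, and they answer two questions of Boggi--Putman--Salter. The constructions rest on a growth gap: the Johnson image of $S$ has strictly smaller exponential growth rate than the Lie algebra of $\pi_1(S)$.
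\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Throughout, $S$ is a closed, connected, orientable surface of genus $g\geq 3$, and $\Gamma=\pi_1(S)$. We identify the extended mapping class group $\mcg$ with $\Out(\Gamma)$. A \emph{curve} is an essential simple closed curve. Following Coulon--Sisto--Wilton \cite{CSW}, we write $\Gamma(n)$ for $\Gamma$ modulo the $n$th powers of all curves, and $\DT^n(S)$ for the subgroup of $\mcg$ generated by the $n$th powers of all Dehn twists.

Killing $\DT^n(S)$ is the first step in a programme of Dehn filling for mapping class groups \cite{Dah,DHS,BHMS}. In the later steps one kills subgroups of finite index supported on larger and larger subsurfaces, until every curve stabiliser has become finite. Behrstock--Hagen--Martin--Sisto showed that this process ends with an infinite hyperbolic group, provided that the hyperbolic groups met along the way are residually finite \cite{BHMS}. Under a hypothesis of the same kind, Wilton deduced the congruence subgroup property \cite{Wil}. The wish to remove such hypotheses is one of the motivations given in \cite{CSW} for studying the finite quotients of $\Gamma(n)$. It has become more pressing with the recent constructions of hyperbolic groups that are not residually finite \cite{OAI1,ST}.

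The known infinite families of finite quotients of $\Gamma(n)$ and of $\mcg/\DT^n(S)$ come from linear representations, either quantum \cite{Fun,KS} or homological \cite{MP,Klu}. These make twists and curves finite, but not the groups carried by larger subsurfaces. Our first theorem shows, unconditionally, that all curve stabilisers can be made finite at once, and that infinitely many finite quotients survive.

\begin{theo}\label{thm: main}
For every prime $p$ there is an epimorphism $\mcg\to Q$ with the following properties.
\begin{enumerate}
\item $Q$ is infinite.
\item The stabiliser of every curve has finite image in $Q$.
\item The kernel is an intersection of congruence subgroups. In particular, $Q$ is residually finite.
\item $Q$ is a torsion group, and the image of some congruence subgroup is a $p$-group.
\end{enumerate}
Moreover, the epimorphism can be chosen to be injective on any given finite subset.
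\end{theo}

Here a \emph{$p$-group} is a group, possibly infinite, whose elements all have $p$-power order. A \emph{congruence subgroup} is one that contains the kernel of $\Out(\Gamma)\to\Out(\Gamma/C)$ for some characteristic subgroup $C$ of finite index in $\Gamma$.

The group $Q$ is a quotient of $\mcg/\DT^n(S)$ for all multiples $n$ of some integer. Much more is true: for a suitable $n$, the group $\mcg$ has arbitrarily large finite quotients in which every mapping class that is not pseudo-Anosov has order dividing $n$. By Schur's theorem on torsion linear groups, every finite-dimensional representation of $Q$, over any field, has finite image. So these finite quotients are of a different nature from those mentioned above.

Let $\curve(S)$ be the curve complex, which is simply connected. Boggi proved that $H_1(\curve(S)/N;\Q)=0$ for every subgroup $N$ of finite index in the mapping class group \cite{Bog}. Putman's recent account of this theorem \cite{Put} explains its role in Ivanov's question on virtual first Betti numbers, and that Boggi's approach to the congruence subgroup property broke down in the passage to integral coefficients. We show that the integral statement fails at every deep enough level.

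\begin{coro}\label{cor: curve complex}
For every prime $p$ there is a congruence subgroup $N_p$ such that, for every subgroup $N$ of finite index in $N_p$:
\begin{enumerate}
\item the reducible elements of $N$ generate a subgroup whose profinite closure has infinite index;
\item $\pi_1(\curve(S)/N)$ surjects onto an infinite, residually finite $p$-group. In particular, $H_1(\curve(S)/N;\F_p)\neq 0$.
\end{enumerate}
\end{coro}

Theorem~\ref{thm: main} is built on a counterpart for the surface group. Call a subgroup of $\Gamma$ \emph{non-filling} if it is conjugate into the fundamental group of a component of the complement of some curve. A loop is non-filling if it generates such a subgroup.

\begin{theo}\label{thm: surface}
There is a constant $q_0$, depending only on $S$, such that for every prime $p$ and every power $q\geq q_0$ of $p$, the group $\Gamma$ has a characteristic quotient $B$ with the following properties.
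\begin{enumerate}
\item $B$ is an infinite, residually finite $p$-group.
\item The image of every non-filling subgroup is finite, of exponent dividing $q$.
\item There are $\Aut(\Gamma)$-invariant subgroups of finite index $B=B_1\geq B_2\geq\cdots$, with trivial intersection, such that a single subgroup of finite index in $\Aut(\Gamma)$ acts by inner automorphisms on every $B/B_k$.
\end{enumerate}
\end{theo}

\begin{coro}\label{cor: power quotient}
For all sufficiently large $n$, the group $\Gamma(n)$ surjects onto an infinite, residually finite torsion group.
\end{coro}

\begin{proof}
Every large enough $n$ is divisible by a prime power $q\geq q_0$. Curves are non-filling, so the corresponding map $\Gamma\to B$ factors through $\Gamma(n)$.
\end{proof}

Answering a question of Kent, Boggi--Putman--Salter proved that the rational homology of any finite cover of $S$ is spanned by loops that project into pairs of pants \cite[Theorem D]{BPS}. They asked whether this holds over $\Z$. It does not, even if all non-filling loops are allowed.

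\begin{coro}\label{cor: homology}
For every prime $p$ there is a characteristic cover $\tilde S\to S$, of degree a power of $p$, such that $H_1(\tilde S;\F_p)$ is not spanned by the loops whose projections to $S$ are non-filling.
\end{coro}

\begin{proof}
Let $B$ be given by Theorem~\ref{thm: surface}. There are finitely many topological types of curves, so some $B_k$ meets the image of every non-filling subgroup trivially. Let $\tilde S$ correspond to the preimage of $B_k$. As $B_k$ is a non-trivial, residually finite $p$-group, it surjects onto $\Z/p\Z$. The composition $\pi_1(\tilde S)\to B_k\to\Z/p\Z$ kills every loop with non-filling projection.
\end{proof}

The same authors asked whether the lifts of curves always span a symplectic subspace of $H_1(\tilde S;\Z)$, and showed that this would imply a positive answer to the previous question \cite[\S1]{BPS}. So this question also has a negative answer.

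The proofs use the Golod--Shafarevich inequality. The obstacle is that each relation must be imposed together with its whole orbit under $\Aut(\Gamma)$, so we need to know that the mapping class group is small compared to $\Gamma$. The ranks of the lower central quotients of $\Gamma$ grow exponentially, at the rate
\[
\lambda=g+\sqrt{g^2-1}\,.
\]
Let $o_k$ be the rank of the image of the $k$th Johnson homomorphism, modulo inner derivations (see \S\ref{subsec: Johnson}).

\begin{theo}\label{thm: gap}
There is $\mu<\lambda$ such that $o_k=O(\mu^k)$.
\end{theo}

By contrast, the space of all outer derivations of degree $k$ has dimension asymptotic to $(\lambda^2-1)\lambda^k/k^2$. Perhaps surprisingly, Theorem~\ref{thm: gap} follows from this estimate, once it is combined with Hain's theorem that the Johnson image is generated in degree one.

\subsection{Questions}

This paper does not decide whether $\Gamma(n)$ is residually finite, as asked in \cite{CSW}, nor whether mapping class groups have the congruence subgroup property or infinite hyperbolic quotients. The Golod--Shafarevich inequality shows that a quotient is infinite, but gives no control over a specified element once the relations are fixed. The following would be the next step.

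\begin{ques}
Given a pseudo-Anosov $f$, is there a residually finite quotient of $\mcg$ in which all curve stabilisers have finite image and $f$ has infinite order?
\end{ques}

The proof of Theorem~\ref{thm: gap} gives no useful value of $\mu$.

\begin{ques}
What is the exponential growth rate of the sequence $(o_k)$?
\end{ques}

Finally, our method has no evident analogue for a free group $F_r$. The outer derivations of degree $k$ of the free Lie algebra form a space of dimension asymptotic to $(r^2-1)r^k/k$. With $k$ in place of $k^2$, the series in the proof of Theorem~\ref{thm: gap} diverges.

\begin{ques}
Does $\Out(F_r)$ have an infinite, residually finite, torsion quotient when $r$ is large?
\end{ques}

\subsection{Outline of the paper}

In Section~\ref{sec: growth} we prove Theorem~\ref{thm: gap}. In Section~\ref{sec: algebra} we deduce that making a set of relations invariant under $\Aut(\Gamma)$ multiplies its Golod--Shafarevich weight by a bounded factor. We then follow Golod's construction of nil algebras \cite{Gol} to obtain an infinite quotient $R$ of the group algebra of $\Gamma$, and prove Theorem~\ref{thm: surface}. For the general method of imposing relations of small weight, see \cite{Ers,EJ}. Monodromy-invariant Burnside-type quotients of surface groups were proposed by Bogomolov--Katzarkov \cite{BK} as a way to disprove the Shafarevich conjecture, to which a counterexample has now been announced \cite{OAI2}. Golod--Shafarevich arguments have also been applied recently to fundamental groups of arithmetic surfaces \cite{Che,KP}.

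The outer action on $B$ cannot prove Theorem~\ref{thm: main}, by Theorem~\ref{thm: surface}(iii). In Section~\ref{sec: action} we use instead the cohomology of $S$ with coefficients in $R$, twisted by a character of order prime to $p$. This is a non-commutative version of the Magnus and Prym representations (cf.\ \cite{Loo}). In Section~\ref{sec: lanterns} we prove that the resulting action has infinite image, by a computation in four-holed spheres. Section~\ref{sec: proof} completes the proofs of Theorem~\ref{thm: main} and Corollary~\ref{cor: curve complex}.

\section{Growth of the Johnson image}\label{sec: growth}

In this section we prove Theorem~\ref{thm: gap}, and restate it as a normal form for automorphisms of $\Gamma$.

\subsection{The Lie ring of the surface group}

Let $\Gamma=\Gamma_1\geq\Gamma_2\geq\cdots$ be the lower central series, and let $L=\bigoplus_k L_k$, where $L_k=\Gamma_k/\Gamma_{k+1}$, be the associated Lie ring. By a theorem of Labute \cite{Lab}, each $L_k$ is free abelian, and $L$ is presented by generators $a_1,b_1,\dots,a_g,b_g$ of degree one and the single relation $\omega=\sum_i[a_i,b_i]$. Write $r_k$ for the rank of $L_k$. Note that $\lambda^2+1=2g\lambda$ and $\lambda>2g-1$.

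\begin{lemm}\label{lem: Labute}
We have $r_k=\lambda^k/k+O(\lambda^{k/2})$. For every field $\F$, the centre of $L\otimes\F$ is trivial.
\end{lemm}

\begin{proof}
The enveloping algebra $U$ of $L\otimes\F$ is the free associative algebra on the generators modulo $\omega$. Order words by length and then lexicographically, with $b_1$ the largest letter. The leading word of $\omega$ is $b_1a_1$, which does not overlap itself. So the words not containing $b_1a_1$ form a basis of $U$.

Counting these words, the Hilbert series of $U$ is $(1-2gt+t^2)^{-1}$. The Poincar\'e--Birkhoff--Witt theorem gives
\[
\prod_{k\geq1}(1-t^k)^{r_k}=(1-\lambda t)(1-\lambda^{-1}t)\,.
\]
Taking logarithms, $\sum_{d\mid k}dr_d=\lambda^k+\lambda^{-k}$, and the estimate follows.

Multiplying a basis word by $a_2$, on either side, gives a basis word. Hence a combination of basis words that commutes with $a_2$ in $U$ does so in the free algebra, and is a polynomial in $a_2$. The same holds for $b_2$, so the centre of $U$ consists of scalars.
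\end{proof}

\begin{lemm}\label{lem: derivations}
The derivations of $L\otimes\Q$ of degree $k\geq1$, modulo inner derivations, form a space of dimension
\[
\lambda^k\left(\frac{\lambda^2}{(k+1)(k+2)}-\frac1{k(k+1)}\right)+O(\lambda^{k/2})\,.
\]
\end{lemm}

\begin{proof}
A derivation of degree $k$ is a choice of images $u_i,v_i\in L_{k+1}\otimes\Q$ for $a_i,b_i$ that lies in the kernel of the map
\[
(L_{k+1}\otimes\Q)^{2g}\to L_{k+2}\otimes\Q\,,\qquad (u_i,v_i)_i\mapsto\sum_i\bigl([u_i,b_i]+[a_i,v_i]\bigr)\,.
\]
This map is onto, because $L$ is generated in degree one. As the centre is trivial, the inner derivations of degree $k$ have dimension $r_k$. The required dimension is therefore
\[
2g\,r_{k+1}-r_{k+2}-r_k=\lambda^k\left(\frac{\lambda^2+1}{k+1}-\frac{\lambda^2}{k+2}-\frac1k\right)+O(\lambda^{k/2})\,.\qedhere
\]
\end{proof}

\subsection{The Johnson filtration}\label{subsec: Johnson}

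Let $J_k$ be the kernel of $\Aut(\Gamma)\to\Aut(\Gamma/\Gamma_{k+1})$. Thus $J_1$ is the Torelli group of $S$ with one marked point. An element $\phi\in J_k$ defines a derivation of $L$ of degree $k$, given on $L_1$ by $x\mapsto\phi(x)x^{-1}$. These \emph{Johnson homomorphisms} identify
\[
\mathfrak j=\bigoplus_{k\geq1}J_k/J_{k+1}
\]
with a graded Lie ring of derivations of $L$; see \cite{Mor}. Conjugation by an element of $\Gamma_k$ lies in $J_k$, and gives the corresponding inner derivation. So $L$ is an ideal of $\mathfrak j$. We set $\mathfrak o=\mathfrak j/L$, and $o_k$ is the rank of its part $\mathfrak o_k$ of degree $k$.

\begin{theo}[Hain \cite{Hai97}]\label{thm: Hain}
For $g\geq3$, the Lie algebra $\mathfrak j\otimes\Q$ is generated by its part of degree one.
\end{theo}

See also the surveys \cite{Hai20,Mor}. The theorem is often quoted for a surface with one boundary component, so we recall how the version with a marked point comes from \cite{Hai97}. The Malcev Lie algebras of $J_1$ and $\Gamma$ carry mixed Hodge structures whose weight filtrations are their lower central series, and the action of the first on the second is a morphism of mixed Hodge structures. Such morphisms are strict. Hence, for $\phi\in J_k$, the derivation $\log\phi$ comes from the $k$th term of the lower central series, which is the assertion.

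\begin{proof}[Proof of Theorem~\ref{thm: gap}]
By Lemma~\ref{lem: derivations}, $o_k=O(\lambda^k/k^2)$, so the series $\sum_k o_k\lambda^{-k}$ converges. Let $u_k$ be the dimension of the part of degree $k$ of the enveloping algebra of $\mathfrak o\otimes\Q$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\sum_{k\geq0}u_k\lambda^{-k}=\prod_{k\geq1}(1-\lambda^{-k})^{-o_k}<\infty\,.
\]
In particular, there is $d\geq1$ such that $\mu=u_d^{1/d}$ is less than $\lambda$. By Theorem~\ref{thm: Hain} the enveloping algebra is generated in degree one, so $u_{k+l}\leq u_ku_l$ for all $k$ and $l$. Therefore $o_k\leq u_k=O(\mu^k)$.
\end{proof}

We use the gap in the following form.

\begin{prop}\label{prop: normal form}
There are a real number $t$ with $1/\lambda<t<1/(2g-1)$, automorphisms $\sigma,\psi_1,\dots,\psi_s,\phi_1,\phi_2,\dots$ of $\Gamma$, and integers $d_j\geq1$, with the following properties.
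\begin{enumerate}
\item $\phi_j\in J_{d_j}$ for every $j$, and $\sum_jt^{d_j}<\infty$.
\item For every prime $p$, each $\psi_i^p$ acts trivially on $H_1(S;\F_p)$.
\item For every $k\geq1$, every automorphism of $\Gamma$ can be written as
\[
\iota\,\sigma^\epsilon\,\psi_1^{m_1}\cdots\psi_s^{m_s}\,\phi_1^{n_1}\phi_2^{n_2}\cdots\phi_j^{n_j}\,\beta
\]
for some $j$, with $\iota$ inner, $\epsilon\in\{0,1\}$, integer exponents, and $\beta\in J_k$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Aut(\Gamma)/J_1$ contains $\Sp_{2g}(\Z)$ with index two. Let $\sigma$ represent the other coset. Tavgen' proved that every element of $\Sp_{2g}(\Z)$ is a product of a bounded number of elementary root matrices \cite{Tav}. So $\Sp_{2g}(\Z)$ is a product of finitely many cyclic groups, each generated by a matrix $u$ with $(u-1)^2=0$. Lift these generators to $\psi_1,\dots,\psi_s$. This gives (ii), and also (iii) for $k=1$.

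By Lemma~\ref{lem: Labute}, the composition $L_k\to J_k/J_{k+1}\to\Hom(L_1,L_{k+1})$ is injective modulo every prime. Hence so is the first map, and its cokernel $\mathfrak o_k$ is free abelian. For each $k$, lift a basis of $\mathfrak o_k$ to $J_k$. List all these lifts as $\phi_1,\phi_2,\dots$, in order of increasing degree, and let $d_j$ be the degree of $\phi_j$. Any $\beta\in J_k$ is the product of an inner automorphism, of powers of the $\phi_j$ with $d_j=k$ taken in order, and of an element of $J_{k+1}$. Since $\Inn(\Gamma)$ is normal, (iii) follows by induction.

Finally, $\sum_jt^{d_j}=\sum_ko_kt^k$. By Theorem~\ref{thm: gap}, this converges when $t>1/\lambda$ is close enough to $1/\lambda$.
\end{proof}

We fix these data for the rest of the paper.

\section{Characteristic quotients of the group algebra}\label{sec: algebra}

Let $\F$ be a finite field of characteristic $p$, let $A=\F[\Gamma]$, and let $\m$ be the augmentation ideal. Each $A/\m^k$ is finite. An ideal $I$ is \emph{closed} if it is equal to its \emph{closure} $\bigcap_k(I+\m^k)$, and \emph{invariant} if it is preserved by $\Aut(\Gamma)$.

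\subsection{Invariant ideals}

We use Vinberg's form of the Golod--Shafarevich theorem \cite{Vin}; see \cite[\S2]{Ers}.

\begin{theo}[Golod--Shafarevich, Vinberg]\label{thm: GS}
Let $\mathcal W$ be a countable family of non-commutative power series in $r$ variables over a field. Suppose that each $w\in\mathcal W$ has no terms of degree less than $d(w)\geq2$. If
\[
1-r\tau+\sum_{w\in\mathcal W}\tau^{d(w)}<0
\]
for some $\tau\in(0,1)$, then the closed ideal generated by $\mathcal W$ has infinite codimension.
\end{theo}

By a \emph{family of relations} in $A$ we mean a countable family $\mathcal W$ of elements $w\in\m^{d(w)}$, with specified integers $d(w)\geq2$. Its \emph{weight} is $\sum_wt^{d(w)}$.

\begin{prop}\label{prop: invariant ideal}
There is $\varepsilon>0$, depending only on $S$, such that every family of relations of weight less than $\varepsilon p^{-s}$ lies in a closed invariant ideal $I\subseteq\m^2$ of infinite codimension.
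\end{prop}

\begin{proof}
Suppose that an automorphism $\phi$ acts trivially on $A/\m^{d+1}$. Expanding its value on a product of $k$ elements of $\m$ shows that $(\phi-1)\m^k\subseteq\m^{k+d}$ for all $k$. This applies to $\phi_j$ with $d=d_j$, since $\Gamma_{d+1}\subseteq1+\m^{d+1}$. It applies to $\psi_i^p$ with $d=1$, since $\m/\m^2=H_1(S;\F)$.

Let $\Omega$ be the family of linear operators on $A$ of the form
\[
D=\sigma^\epsilon\ \prod_{i=1}^s\psi_i^{l_i}(\psi_i^p-1)^{m_i}\ \prod_{j\geq1}(\phi_j-1)^{n_j}\,,
\]
where $\epsilon\in\{0,1\}$, $0\leq l_i<p$, $m_i\geq0$, $n_j\geq0$, almost all $n_j$ vanish, and the products are taken in order. Set $|D|=\sum_im_i+\sum_jn_jd_j$. Then $D\m^k\subseteq\m^{k+|D|}$, and
\begin{equation}\label{eqn: Omega}
\sum_{D\in\Omega}t^{|D|}=Cp^s\,,\qquad\text{where}\quad C=2(1-t)^{-s}\prod_{j\geq1}(1-t^{d_j})^{-1}\,.
\end{equation}
The constant $C$ is finite by Proposition~\ref{prop: normal form}(i).

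Let $\mathcal W$ be a family of relations, and let $I$ be the closure of the ideal generated by the elements $Dw$, for $D\in\Omega$ and $w\in\mathcal W$. Clearly $\mathcal W\subseteq I\subseteq\m^2$. We claim that $\alpha(w)\in I$ for all $\alpha\in\Aut(\Gamma)$ and $w\in\mathcal W$. Fix $k$, and write $\alpha$ as in Proposition~\ref{prop: normal form}(iii). The factor $\beta$ acts trivially on $A/\m^k$. As this ring is finite, the exponents can be made non-negative without changing the action on it. By the binomial theorem, $\iota^{-1}\alpha$ then acts on $A/\m^k$ as a linear combination of elements of $\Omega$. Inner automorphisms preserve all ideals, so $\alpha(w)\in I+\m^k$, which proves the claim.

Conversely, each $Dw$ is a linear combination of elements $\alpha(w)$. So $I$ is the closure of the ideal generated by the orbits of the elements of $\mathcal W$, and is therefore invariant.

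Let $F$ be the free group on the standard generators of $\Gamma$. The Magnus expansion identifies $\F[F]$, modulo the $k$th power of its augmentation ideal, with the power series in $2g$ variables modulo terms of degree at least $k$. Consequently $\varprojlim A/(I+\m^k)$ is the quotient of the power series ring by the closed ideal generated by the surface relation, which has degree $2$, and by lifts of the elements $Dw$ of degree at least $d(w)+|D|$. By \eqref{eqn: Omega} and Theorem~\ref{thm: GS}, this quotient has infinite dimension if
\[
1-2gt+t^2+Cp^s\sum_{w\in\mathcal W}t^{d(w)}<0\,.
\]
Since $1/\lambda<t<\lambda$, the number $\varepsilon=(2gt-1-t^2)/C$ is positive, and it has the required property.
\end{proof}

\subsection{An infinite nil algebra}

We now choose the relations. Besides Proposition~\ref{prop: invariant ideal}, the point is that the complement of a non-separating curve has free fundamental group of rank $2g-1<\lambda$.

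\begin{theo}\label{thm: ring}
There is $q_0$, depending only on $S$, with the following property. For every finite field $\F$ of characteristic $p$ and every power $q\geq q_0$ of $p$, there is an invariant ideal $I\subseteq\m^2$ such that $R=A/I$ and $\n=\m/I$ satisfy:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R infinite} $R$ is infinite, and $\bigcap_k\n^k=0$;
\item\label{R nil} every square matrix with entries in $\n$ is nilpotent;
\item\label{R periodic} every automorphism of $\Gamma$ acts on $R$ with finite order;
\item\label{R subsurface} the image in $R^\times$ of every non-filling subgroup is finite, of exponent dividing $q$;
\item\label{R inner} in $\Aut(R/\n^k)$, the image of $\Inn(\Gamma)$ has index in the image of $\Aut(\Gamma)$ that is bounded independently of $k$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\Lambda\leq\Gamma$ be the fundamental group of the complement of a non-separating curve, with free basis $y_1,\dots,y_{2g-1}$. The first family of relations consists of all the products
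\[
(y_{i_1}-1)(y_{i_2}-1)\cdots(y_{i_q}-1)\in\m^q\,.
\]
Its weight is $((2g-1)t)^q$. As $(2g-1)t<1$ and $p\leq q$, there is $q_0\geq2$ such that this is less than $\frac12\varepsilon p^{-s}$ whenever $q\geq q_0$.

We add three more families. Below, $x$ runs over the $2g$ standard generators of $\Gamma$.
\begin{itemize}
\item For each square matrix $Z$ over $\m$, choose $d\geq2$ and take the entries of $Z^d$, which lie in $\m^d$.
\item For each $\alpha\in\Aut(\Gamma)$, choose $d\geq2$, and then $e\geq1$ such that $\alpha^e$ acts trivially on $A/\m^d$. Take the elements $\alpha^e(x)-x\in\m^d$.
\item Choose $j_0$, and take the elements $\phi_j(x)-x\in\m^{d_j+1}$ for all $j>j_0$.
\end{itemize}
There are only countably many $Z$ and $\alpha$, and $\sum_jt^{d_j}$ converges. So the choices can be made in such a way that these three families have total weight less than $\frac12\varepsilon p^{-s}$. Let $I$ be given by Proposition~\ref{prop: invariant ideal}. Then \ref{R infinite}, \ref{R nil} and \ref{R periodic} hold.

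In $R$, the elements $y_i-1$ generate a non-unital algebra in which all products of $q$ elements vanish. Hence the image of $\Lambda$ is finite, and each of its elements $y$ satisfies $y^q-1=(y-1)^q=0$. Each side of a separating curve misses a non-separating curve on the other side. So, by change of coordinates, every non-filling subgroup lies in $\alpha(\Lambda)$ for some automorphism $\alpha$. As $I$ is invariant, \ref{R subsurface} follows.

The $\psi_i$ and $\phi_j$ all act on $R$ with finite order, and almost all of them act trivially. So the products $\sigma^\epsilon\psi_1^{m_1}\cdots\psi_s^{m_s}\phi_1^{n_1}\cdots\phi_j^{n_j}$ induce only finitely many automorphisms of $R$. Now \ref{R inner} follows from Proposition~\ref{prop: normal form}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: surface}]
Take $\F=\F_p$. Let $B$ be the image of $\Gamma$ in $R^\times$, and let $B_k=B\cap(1+\n^k)$. Since $B$ spans $R$, it is infinite. The $B_k$ are invariant, have finite index, and intersect trivially. By \ref{R nil}, the group $1+\n$ is a $p$-group. This proves (i), and (ii) is \ref{R subsurface}. The kernels of the maps $\Aut(\Gamma)\to\Out(B/B_k)$ form a decreasing sequence, and have bounded index by \ref{R inner}. So the sequence stabilises, which proves (iii).
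\end{proof}

\section{An action on a matrix algebra}\label{sec: action}

Let $\F$ be a finite field of characteristic $p$, let $R$ be as in Theorem~\ref{thm: ring}, and let $\chi\colon\Gamma\to\F^\times$ be a non-trivial character. The stabiliser $G_\chi$ of $\chi$ has finite index in $\mcg$. In this section we make $G_\chi$ act on a matrix algebra over $R$. Note that $R=\F\oplus\n$ is a local ring, by \ref{R nil}.

\subsection{Twisted cohomology}

Write $\bar\gamma$ for the image of $\gamma\in\Gamma$ in $R$, and define
\[
\rho\colon\Gamma\to R^\times\,,\qquad\rho(\gamma)=\chi(\gamma)\bar\gamma\,.
\]
Left multiplication by $\rho(\gamma)$ defines a local system $\mathcal L$ of right $R$-modules on $S$. Let $H=H^1(S;\mathcal L)$. Its elements are represented by the maps $f\colon\Gamma\to R$ with $f(\gamma\delta)=f(\gamma)+\rho(\gamma)f(\delta)$.

\begin{lemm}\label{lem: free}
The right $R$-module $H$ is free of rank $m=2g-2$. For every $k\geq1$, the cohomology with coefficients in $R/\n^k$ is $H/H\n^k$.
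\end{lemm}

\begin{proof}
The cellular cochain complex has the form $R\to R^{2g}\to R$. Modulo $\n$ it computes the cohomology of $S$ twisted by $\chi$, which vanishes in degrees $0$ and $2$. So the matrix of each differential has an entry that is a unit. Thus the first map is split injective and the second is split surjective. The complex is therefore the sum of a contractible complex and of $H$, which is projective and hence free.
\end{proof}

Let $E=\End_R(H)\cong M_m(R)$, and let $E_k\cong M_m(\n^k)$ be the ideal of endomorphisms with image in $H\n^k$. Then $E_k=E_1^k$, each $E/E_k$ is finite, and $\bigcap_kE_k=0$. By \ref{R nil}, $1+E_1$ is a $p$-group. It has finite index in $E^\times$, so \emph{$E^\times$ is a torsion group}.

Suppose that $\phi\in\Aut(\Gamma)$ preserves $\chi$, and write $\phi_R$ for the induced automorphism of $R$. Then $\rho\circ\phi=\phi_R\circ\rho$, so the formula
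\[
\phi\cdot f=\phi_R\circ f\circ\phi^{-1}
\]
defines an action on $H$. It is semilinear, in the sense that $\phi\cdot(fr)=(\phi\cdot f)\phi_R(r)$. So conjugation by $\phi$ is an automorphism of the $\F$-algebra $E$, and it preserves each $E_k$.

\begin{lemm}
Inner automorphisms of $\Gamma$ act trivially on $E$.
\end{lemm}

\begin{proof}
If $\phi$ is conjugation by $\delta$, then
\[
(\phi\cdot f)(\gamma)=\rho(\delta)f(\delta^{-1}\gamma\delta)\rho(\delta)^{-1}=\bigl(f(\gamma)+(\rho(\gamma)-1)f(\delta)\bigr)\rho(\delta)^{-1}\,.
\]
Thus $\phi$ acts on $H$ as right multiplication by $\rho(\delta)^{-1}$, which commutes with every element of $E$.
\end{proof}

We obtain a homomorphism
\[
\Phi\colon G_\chi\to\Aut(E)\,.
\]
If $\phi_R$ is the identity, then $\phi$ acts on $H$ as an element of $E^\times$, and $\Phi(\phi)$ is conjugation by that element.

\subsection{Finiteness properties}

Write $G_\chi[k]$ for the kernel of the action of $G_\chi$ on $E/E_k$, so that $\ker\Phi=\bigcap_kG_\chi[k]$.

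\begin{prop}\label{prop: finiteness}
The homomorphism $\Phi$ has the following properties.
\begin{enumerate}
\item The image of $\Phi$ is a torsion group, and $\Phi(G_\chi[2])$ is a $p$-group.
\item Each $G_\chi[k]$ is a congruence subgroup.
\item For every curve $c$, the kernel of $\Phi$ contains a subgroup of finite index in the stabiliser of $c$ in $\mcg$.
\end{enumerate}
\end{prop}

\begin{proof}
By \ref{R periodic}, every element of the image has a power that is conjugation by an element of the torsion group $E^\times$. An automorphism of $E$ that is trivial on $E/E_2$ is trivial on every $E_k/E_{k+1}$, so it has $p$-power order on every $E/E_k$. This proves (i).

Let $f_1,\dots,f_m$ be cocycles that represent a basis of $H$. Define a homomorphism $\theta\colon\Gamma\to R^m\rtimes R^\times$ by
\[
\theta(\gamma)=\bigl((f_1(\gamma),\dots,f_m(\gamma)),\rho(\gamma)\bigr)\,.
\]
If $\theta\circ\phi=\theta$, then $\phi$ preserves $\chi$, acts trivially on $R$ and fixes each $f_i$. So it acts trivially on $E$. In the same way, if $\phi$ preserves the reduction of $\theta$ modulo $\n^k$, then it acts trivially on $E/E_k$. This reduction is a homomorphism to a finite group, so it factors through a finite characteristic quotient of $\Gamma$. This proves (ii).

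For (iii), we may suppose that the base point lies on $c$. Let $V$ be a closed annular neighbourhood of $c$, and fix arcs $\eta_+$ and $\eta_-$ in $V$ from the base point to the two boundary circles. The homeomorphisms that fix $V$ pointwise define a subgroup $\Delta\leq\Aut(\Gamma)$, whose image has finite index in the stabiliser of $c$.

Let $\Sigma\subseteq\Gamma$ consist of the loops that leave along $\eta_+$ or $\eta_-$, follow a path outside the interior of $V$, and return along $\eta_+$ or $\eta_-$. The set $\Sigma$ generates $\Gamma$ and is preserved by $\Delta$. It is a union of at most four cosets of finitely generated non-filling subgroups. If $\Lambda$ is such a subgroup, then $\rho(\Lambda)$ is finite by \ref{R subsurface}. Hence $\theta(\Lambda)$ is finitely generated and has an elementary abelian subgroup of finite index, so it is finite. Therefore $\theta(\Sigma)$ is finite.

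The homomorphisms $\theta\circ\phi$, for $\phi\in\Delta$, all send a fixed finite generating subset of $\Sigma$ into $\theta(\Sigma)$. So there are finitely many of them, and a subgroup of finite index in $\Delta$ preserves $\theta$.
\end{proof}

\section{Lanterns}\label{sec: lanterns}

It remains to find a character for which the image of $\Phi$ is infinite.

\begin{theo}\label{thm: infinite}
For every prime $p$, there are a finite field $\F$ of characteristic $p$ and a non-trivial character $\chi\colon\Gamma\to\F^\times$ such that $\Phi$ has infinite image, for any $R$ as in Theorem~\ref{thm: ring}.
\end{theo}

In this section, $\chi$ always takes values in the $\ell$th roots of unity, for some prime $\ell\neq p$. We first show that certain multitwists act on $H$ as reflections, much as in the work of Deligne--Mostow \cite{DM}. We then show that finitely many of these reflections generate an infinite algebra. Since $R$ is local, this can be checked modulo $\n^2$, where $R$ becomes commutative and one can take traces. The use of traces is modelled on an argument from the deformation theory of representations \cite{Car}.

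\subsection{Pairs of pants}

Call a compact subsurface $Y\subseteq S$ \emph{acyclic at the boundary} if $\chi$ is non-trivial on each component of $\partial Y$. For such a component $c$, the element $\rho(c)-1$ is a unit, so $H^*(\partial Y;\mathcal L)=0$. Write $Y^c$ for the closure of the complement of $Y$. By the Mayer--Vietoris sequence, restriction gives an isomorphism
\[
H\cong H^1(Y;\mathcal L)\oplus H^1(Y^c;\mathcal L)\,.
\]
Let $e_Y\in E$ be the projection onto the first summand. It depends only on the isotopy class of $Y$. If $Y$ is a pair of pants, then $H^1(Y;\mathcal L)$ is the cokernel of a split injection $R\to R^2$, so $e_YH$ is free of rank one.

\begin{lemm}\label{lem: reflection}
Let $P$ be a pair of pants that is acyclic at the boundary. There is $\zeta\in\F\setminus\{0,1\}$ such that conjugation by
\[
u_P=1+(\zeta-1)e_P\in E^\times
\]
belongs to the image of $\Phi$.
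\end{lemm}

\begin{proof}
Fix a primitive $\ell$th root of unity $\xi\in\F$. Choose disjoint collars $S^1\times[0,1]$ on the outside of the boundary curves $c_1,c_2,c_3$ of $P$, with $c_i=S^1\times\{1\}$. We may assume that the base point lies outside $P$ and the collars. The order of $\bar c_i$ is a power of $p$, and $\chi(c_i)$ has order $\ell$. So there is an integer $n_i$ such that the holonomy of $\mathcal L$ along $n_i$ turns around the $i$th collar is multiplication by $\xi$.

Let $\tau$ be the multitwist given on the $i$th collar by $(\vartheta,z)\mapsto(\vartheta+2\pi n_iz,z)$, and by the identity elsewhere. Lift $\tau$ to $\mathcal L$ over each collar by parallel transport through the angle $2\pi n_iz$. This lift is the identity where $z=0$, and is multiplication by $\xi$ where $z=1$. It therefore extends to an automorphism of $\mathcal L$ covering $\tau$, equal to multiplication by $\xi$ over $P$ and to the identity outside $P$ and the collars.

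The lift is the identity on the fibre over the base point. Hence $\rho\circ\tau_*=\rho$, so $\tau_*$ preserves $\chi$ and acts trivially on $R$, and its action on $H$ is the one induced by the lift. This action is multiplication by $\xi^{\pm1}$ on $H^1(P;\mathcal L)$, and is the identity on $H^1(P^c;\mathcal L)$.
\end{proof}

\subsection{A trace formula}

Since $I\subseteq\m^2$, the ring
\[
R'=R/\n^2=\F\oplus H_1(S;\F)
\]
is commutative, with zero multiplication on $H_1(S;\F)$. The image of $\rho(\gamma)$ in $R'$ is $\chi(\gamma)(1+[\gamma])$. For $x\in E$, let $\tr(x)\in R'$ be the trace of $x$ on the free $R'$-module $H/H\n^2$.

\begin{defi}
A \emph{lantern} is a subsurface $X\subseteq S$, identified with a disc with three symmetrically placed holes, whose coherently oriented inner boundary curves $c_1,c_2,c_3$ are linearly independent in $H_1(S;\Z)$. Its \emph{pairs of pants} are $P_{12}$, $P_{23}$ and $P_{31}$, where $P_{ij}$ is a regular neighbourhood in $X$ of $c_i$, $c_j$ and the straight arc between them.
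\end{defi}

For a cyclic permutation $(i,j,k)$ of $(1,2,3)$, consider the rational function
\[
\kappa_j(x_1,x_2,x_3)=\frac{x_j(1-x_i)(1-x_k)}{(1-x_ix_j)(1-x_jx_k)}\,.
\]

\begin{lemm}\label{lem: trace}
Suppose that a lantern $X$ and its pairs of pants are acyclic at the boundary. Let $x_i\in R'$ be the image of $\rho(c_i)$. Then, for each cyclic permutation $(i,j,k)$,
\[
\tr(e_{P_{ij}}e_{P_{jk}})=\kappa_j(x_1,x_2,x_3)\,.
\]
\end{lemm}

\begin{proof}
By symmetry we may take $j=2$. By Lemma~\ref{lem: free} we may work with coefficients in $R'$. Both projections vanish on the summand $H^1(X^c)$ and preserve the summand $H^1(X)$, so it is enough to compute on the latter.

Choose based loops $c_1,c_2,c_3$ that freely generate $\pi_1(X)$, in the standard way. Then $P_{12}$ and its complement in $X$ carry the subgroups $\langle c_1,c_2\rangle$ and $\langle c_1c_2,c_3\rangle$, while $P_{23}$ and its complement carry $\langle c_2,c_3\rangle$ and $\langle c_1,c_2c_3\rangle$.

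A cocycle $f$ defines an affine action $\gamma\cdot z=\rho(\gamma)z+f(\gamma)$ on $R'$. It is a coboundary on a subgroup exactly when that subgroup has a fixed point. Each $c_i$ has a unique fixed point $z_i=f(c_i)/(1-x_i)$. After subtracting a coboundary we may assume that $z_2=0$, and then $(z_1,z_3)$ are coordinates on $H^1(X)$. The fixed points of $c_1c_2$ and of $c_2c_3$ are respectively
\[
\frac{1-x_1}{1-x_1x_2}\,z_1\qquad\text{and}\qquad\frac{x_2(1-x_3)}{1-x_2x_3}\,z_3\,.
\]
The projection $e_{P_{12}}$ keeps $z_1$, and moves the fixed point of $c_3$ to that of $c_1c_2$. The projection $e_{P_{23}}$ keeps $z_3$, and moves the fixed point of $c_1$ to that of $c_2c_3$. That is,
\[
e_{P_{12}}(z_1,z_3)=\Bigl(z_1,\ \frac{1-x_1}{1-x_1x_2}\,z_1\Bigr)\,,\qquad
e_{P_{23}}(z_1,z_3)=\Bigl(\frac{x_2(1-x_3)}{1-x_2x_3}\,z_3,\ z_3\Bigr)\,.
\]
The trace of the product is $\kappa_2$.
\end{proof}

\subsection{Choosing the character}

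Say that $\chi$ is \emph{generic} for a lantern $X$ if $X$ and its pairs of pants are acyclic at the boundary, and the Jacobian determinant of $(\kappa_1,\kappa_2,\kappa_3)$ does not vanish at $(\chi(c_1),\chi(c_2),\chi(c_3))$.

\begin{lemm}\label{lem: generic}
Given a prime $p$ and finitely many lanterns, there are a prime $\ell\neq p$ and a character $\chi$, with values in the $\ell$th roots of unity of a finite field of characteristic $p$, that is generic for all of them.
\end{lemm}

\begin{proof}
At the origin, $\kappa_j$ equals $x_j$ up to terms of higher order. So the Jacobian determinant takes the value $1$ there, and is a non-zero rational function over $\F_p$. For each lantern the classes $[c_i]$ are independent, so $x_i\mapsto[c_i]$ embeds $\F_p[x_1,x_2,x_3]$ in the ring of Laurent polynomials $\F_p[H_1(S;\Z)]$. The other conditions ask that $1-x_i$, $1-x_ix_j$ and $1-x_1x_2x_3$ do not vanish. Thus $\chi$ is generic for all the lanterns as soon as one non-zero Laurent polynomial in $2g$ variables does not vanish at $\chi$.

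Multiplying by a monomial, we may assume that this is a polynomial. If $\ell\neq p$ is a prime larger than its degree, then it cannot vanish on all $2g$-tuples of $\ell$th roots of unity.
\end{proof}

\begin{lemm}\label{lem: family}
There is a finite family of lanterns $X_0,X_1,\dots,X_{2g}$, each sharing a pair of pants with $X_0$ up to isotopy, whose inner boundary curves generate $H_1(S;\Z)$.
\end{lemm}

\begin{proof}
Let $a_1,b_1,\dots,a_g,b_g$ be a geometric symplectic basis of curves. Choose a tripod with one end on each of $a_1,a_2,a_3$, and otherwise disjoint from the basis curves. Let $X_0$ be a regular neighbourhood of the union of the tripod with $a_1,a_2,a_3$. This is a lantern. Its pair of pants $P_{ij}$ is a neighbourhood of $a_i$, $a_j$ and two legs of the tripod, and has connected complement.

Let $d$ be one of the $2g$ basis curves, say $a_k$ or $b_k$. Choose $P_{ij}$ with $k\notin\{i,j\}$, so that $d$ is disjoint from $P_{ij}$. Join $d$, by an arc outside $P_{ij}$, to the boundary curve of $P_{ij}$ that is parallel to neither $a_i$ nor $a_j$. A regular neighbourhood of $P_{ij}$, $d$ and the arc is a lantern. Its inner boundary curves are parallel to $a_i$, $a_j$ and $d$, and $P_{ij}$ is one of its pairs of pants.
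\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: infinite}]
Let $\chi$ be generic for the lanterns of Lemma~\ref{lem: family}, and let $\mathcal P$ be the finite set of their pairs of pants. Let $E_0\subseteq E$ be the unital $\F$-algebra generated by the projections $e_P$, for $P\in\mathcal P$. We first show that $E_0$ is infinite.

For $P\in\mathcal P$, a choice of generator of $e_PH$ identifies $e_PEe_P$ with $R$. Let $R_P\subseteq R$ be the unital subalgebra corresponding to $e_PE_0e_P$, and let $T_P$ be its image in $R'$. Then
\[
T_P=\{\tr(x)\mid x\in e_PE_0e_P\}\,.
\]
Since $T_P$ is finite, it contains the inverse of each of its elements that is a unit in $R'$.

Let $P$ and $P'$ be two of the pairs of pants of one lantern, and let $\kappa=\tr(e_Pe_{P'})=\tr(e_Pe_{P'}e_P)\in T_P$. By Lemma~\ref{lem: trace}, $\kappa$ is a unit. If $x\in e_{P'}E_0e_{P'}$, then $x$ acts on $H/H\n^2$ as $\tr(x)e_{P'}$. Therefore
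\[
\tr(x)=\kappa^{-1}\tr(e_Pxe_P)\in T_P\,.
\]
So $T_{P'}\subseteq T_P$, and equality holds by symmetry. Each lantern shares a pair of pants with $X_0$, so all the $T_P$ are equal to a single subalgebra $T$ of $R'$.

By Lemma~\ref{lem: trace} again, for each lantern, $T$ contains the three elements
\[
\kappa_j(x_1,x_2,x_3)=\kappa_j+\sum_{i=1}^3\frac{\partial\kappa_j}{\partial x_i}\,\chi(c_i)\,[c_i]\,,
\]
where the functions on the right are evaluated at $(\chi(c_1),\chi(c_2),\chi(c_3))$. As $\chi$ is generic, $T$ contains $[c_1]$, $[c_2]$ and $[c_3]$. These classes span $H_1(S;\F)$ as the lantern varies, so $T=R'$.

Thus $R_P\cap\n$ surjects onto $\n/\n^2$. Taking products, $R_P\cap\n^k$ surjects onto $\n^k/\n^{k+1}$ for every $k$, and so $R_P$ surjects onto every $R/\n^k$. By \ref{R infinite}, $R_P$ is infinite, and hence so is $E_0$.

Now let $W\leq E^\times$ be generated by the elements $u_P$ of Lemma~\ref{lem: reflection}, for $P\in\mathcal P$. Its linear span is $E_0$, so $W$ is infinite. If the image of $\Phi$ were finite, then a subgroup of finite index in $W$ would be central in $E$. But $W$ is a finitely generated torsion group, so it would then be finite. This contradiction completes the proof.
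\end{proof}

\section{Torsion quotients of mapping class groups}\label{sec: proof}

We can now assemble the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Choose $\F$ and $\chi$ by Theorem~\ref{thm: infinite}, and then $R$ by Theorem~\ref{thm: ring}. The kernel of $\Phi$ is normal in $G_\chi$, so it has finitely many conjugates in $\mcg$. Let $K$ be their intersection, and set $Q=\mcg/K$.

The group $Q$ is infinite by Theorem~\ref{thm: infinite}. Proposition~\ref{prop: finiteness}(iii) holds for every curve, so each conjugate of $\ker\Phi$ contains a subgroup of finite index in each curve stabiliser. Hence so does $K$. By Proposition~\ref{prop: finiteness}(ii), $K$ is an intersection of congruence subgroups, namely the normal cores of the $G_\chi[k]$. The image in $Q$ of the normal core of $G_\chi[2]$ embeds in a finite product of copies of $\Phi(G_\chi[2])$. By Proposition~\ref{prop: finiteness}(i) it is a $p$-group, and so $Q$ is a torsion group.

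The congruence subgroups of $\mcg$ intersect trivially, by Grossman's proof of residual finiteness \cite{Gro}. So any finite subset embeds in the quotient by some normal congruence subgroup. Replacing $K$ by its intersection with that subgroup preserves the four properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: curve complex}]
Let $K$ and $Q$ be as above. The stabiliser of a simplex of $\curve(S)$ is virtually contained in the stabiliser of a curve, so it has finite image in $Q$. There are finitely many orbits of simplices. Hence there is a normal congruence subgroup $N_p$ whose image in $Q$ is a $p$-group and meets the image of every simplex stabiliser trivially.

Let $N$ have finite index in $N_p$. Every reducible element of $N$ lies in $K$, which has infinite index and is closed in the profinite topology. This proves (i).

After a barycentric subdivision, the quotients of $\curve(S)$ by $N$ and by $N\cap K$ are connected cell complexes. All the stabilisers of cells in $N$ lie in $K$, so $N/(N\cap K)$ permutes the cells of $\curve(S)/(N\cap K)$ freely. Thus
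\[
\curve(S)/(N\cap K)\to\curve(S)/N
\]
is a regular covering, and $\pi_1(\curve(S)/N)$ surjects onto $N/(N\cap K)$. The latter has finite index in $Q$, and is an infinite, residually finite $p$-group. In particular it surjects onto $\Z/p\Z$, which proves (ii).
\end{proof}

\end{document}
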